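\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}

\title{Uniformly quasiregular mappings with many exceptional points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A rational map has at most two exceptional points and at most two completely invariant Fatou components. For uniformly quasiregular mappings and quasiregular semigroups, the known bound on the exceptional set is Rickman's constant, which depends on the dilatation. In this paper, we show that this dependence is necessary. For $n\geq 3$, every finite set $E\subset S^n$ with at least three points is the exceptional set of a uniformly quasiregular mapping. The Fatou components of this mapping are the completely invariant basins of the points of $E$, and they form Lakes of Wada. Rescaling the iterates gives a short new proof of the theorem of Rickman and of Drasin and Pankka that a quasiregular mapping of $\R^n$ can omit any finite set.
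\end{abstract}

\maketitle

\section{Introduction}

A point is exceptional for a rational map of degree at least two if its backward orbit is finite. Montel's Theorem leaves room for only two such points, as for $z^2$. There can also be no more than two completely invariant components of the Fatou set, see \cite{Beardon}.

In higher dimensions, the role of rational maps is played by the uniformly quasiregular (uqr) mappings of Iwaniec and Martin \cite{IM}, whose iterates share a bound $K$ on the dilatation. Here the theorems of Picard and Montel hold with three omitted values replaced by Rickman's constant $q(n,K)$, and so this constant enters the dynamics. A uqr map has fewer than $q(n,K)$ exceptional points, see \cite{HMM}. Fletcher \cite[Propositions 3.4 and 3.6]{Fletcher} gives the same bound for quasiregular semigroups, and characterizes the Julia set as the smallest closed backward invariant set with at least $q(n,K)$ points. It is natural to ask whether the constant belongs in these statements or only in their proofs. In dimension two it is not needed, since every uqr map of $S^2$ is conjugate to a rational map \cite{Hinkkanen}.

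In value distribution theory the answer is known. Rickman \cite{Rickman85} for $n=3$, and Drasin and Pankka \cite{DP} for all $n\geq 3$, constructed quasiregular mappings of $\R^n$ omitting any given finite set. Developing these methods, Pankka and Wu obtained mappings of arbitrarily large degree and bounded dilatation onto spheres with several holes \cite{PW1}, and studied Lakes of Wada \cite{PW2}. These long constructions do not yield the iterates of a single map. The known uqr maps come mainly from the Schr\"oder equation \cite{Mayer} or from traps \cite{IM,FW}; see \cite{FM1,FM2,MP} for recent examples and for lists of the known Julia sets. We are not aware of an earlier example with three exceptional points.

Our purpose is to prove the dynamical form of the theorem of Rickman, Drasin and Pankka. The main result, Theorem \ref{thm:main}, is that \emph{for $n\geq 3$, every finite set $E\subset S^n$ with at least three points is the exceptional set of a uqr map}. The Fatou set of the map has exactly $|E|$ components. Each is completely invariant and has the whole Julia set as its boundary. We do not use the results of \cite{Rickman85,DP,PW1,PW2}, and the theorem on omitted values comes out as a corollary.

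The proof has two parts. We first fold a box over itself so that each of several lakes has connected pre-image, and so that the pre-image of the land between the lakes is a very thin layer along a fixed polyhedral surface. Connecting up the pre-images of a lake is an idea that goes back to \cite{Rickman85}, and the lakes will serve as traps in the sense of \cite{IM}. This model map has distortion on the thin layer, which may build up under iteration. In the second part we remove the excess at each generation by corrugating the pre-images of the surface, using a simple form of the technique of Nash \cite{Nash}, Kuiper \cite{Kuiper} and Gromov \cite{Gromov}. The point is that the distortion left after corrugating does not depend on how much there was before.

The paper is arranged as follows. Section two contains background material. In section three we construct the model map and describe its iterates locally. In section four we carry out the corrugations. These two sections take place in dimension three. In section five we pass to dimension $n$ and prove the main theorem and its corollaries.

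\section{Preliminaries}

\subsection{Quasiregular mappings}

A continuous map $f\in W^{1,n}_{loc}$ is {\it $K$-quasiregular} if
\[ K^{-1}|Df|^n\leq \det Df\leq K\min_{|h|=1}|Df\,h|^n \]
almost everywhere. We take the following facts from \cite{Rickman}. A non-constant quasiregular map is open, discrete and sense-preserving, and images and pre-images of null sets are null. A locally uniform limit of $K$-quasiregular maps is $K$-quasiregular, possibly constant. If $f:S^n\to S^n$ has degree $d\geq1$, then the local indices on each fibre sum to $d$, and each component of the pre-image of a domain is mapped onto that domain.

\begin{theorem}[\cite{Rickman}, Theorem IV.2.1, and \cite{Miniowitz}]
\label{thm:normal}
There is $q=q(n,K)$ such that a non-constant $K$-quasiregular map $\R^n\to S^n$ omits fewer than $q$ points. If a family of $K$-quasiregular maps from a domain $U\subset\R^n$ to $S^n$ is not normal, then:
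\begin{enumerate}[(i)]
\item fewer than $q$ points are omitted by all of its members;
\item there are members $f_i$, points $x_i$ in a compact subset of $U$ and numbers $\rho_i\to0$ such that $f_i(x_i+\rho_ix)$ converges locally uniformly to a non-constant $K$-quasiregular map $\R^n\to S^n$.
\end{enumerate}
\end{theorem}

We need Sullivan's Annulus Theorem in the following form.

\begin{theorem}[see \cite{TV}]
\label{thm:annulus}
Let $U\subset S^n$ be a domain and $\beta$ a sense-preserving quasiconformal embedding of a neighbourhood of $x\in U$ into $U$. Then some quasiconformal map of $S^n$ agrees with $\beta$ near $x$ and with the identity outside a compact subset of $U$.
\end{theorem}

\subsection{Uqr maps and exceptional points}

A non-constant, non-injective map $f:S^n\to S^n$ is {\it uqr} if its iterates are all $K$-quasiregular for some $K$. The Fatou set $F(f)$ is the largest open set on which the iterates are normal, and the Julia set $J(f)$ is its complement. The exceptional set $\mathcal{E}(f)$ consists of the points with finite backward orbit. These lie on superattracting cycles, and hence in $F(f)$, see \cite{HMM}.

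If $U$ is the basin of a superattracting fixed point, then $\partial U=J(f)$. Indeed, Theorem \ref{thm:normal}(i) gives $J(f)\subset\partial U$. Conversely, a Fatou component meeting $U$ lies in $U$, because a limit function that is constant on an open set is constant.

\subsection{Boxes and folds}

A {\it box} is a set $Q=\prod_i[0,l_i]\subset\R^n$. Let $\Gamma_Q$ be the group generated by the reflections in its faces, and let $\pi_Q:\R^n\to Q$ be the $\Gamma_Q$-invariant map that is the identity on $Q$. We write $\tau=\pi_{[0,1]}$. The fixed hyperplanes of the reflections in $\Gamma_Q$ are its {\it mirrors}.

A map $\varphi:Q\to Q'$ between boxes is {\it regular} at $z$ if $\varphi\circ\pi_Q=\pi_{Q'}\circ\psi$ near $z$ in $\R^n$, for some smooth local diffeomorphism $\psi$. Products and compositions of regular maps are regular. If $Q'$ is obtained by halving one side of $Q$, we call $\pi_{Q'}:Q\to Q'$ a {\it fold}. Folds are regular everywhere, and $\tau:[0,2^i]\to[0,1]$ is a composition of $i$ folds.

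The {\it double} $\widehat Q$ consists of two copies of $Q$ glued along $\partial Q$. With its path metric it is bi-Lipschitz to $S^n$, so we may measure derivatives and dilatations in the flat metric. A bi-Lipschitz homeomorphism between boxes has a sense-preserving lift to the doubles, and so does a fold. A lifted fold has degree two, and branches at the points of $\partial Q$ on the mid-hyperplane. Up to bi-Lipschitz changes of variable in the source and target, it is the restriction to the unit sphere of the winding map
\[ W(x,\zeta)=(x,\zeta^2/|\zeta|),\]
where $\zeta\in\C$ and $x$ stands for the remaining real coordinates. To see this, identify $Q'$ with a quarter of the sphere so that the folding face is one of its two sides, and extend by reflections. The lifted fold is then the quotient by a half-turn.

We next recall a power-type map in the sense of Mayer \cite{Mayer}.

\begin{lemma}
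\label{lem:power}
Let $n\geq3$ and $\mu=2^{1/(n-1)}$. There is a uqr map $\mathcal{P}$ of degree two with $|\mathcal{P}(x)|=|x|^{\mu}$ on $\R^n$. Near any branch point $b$, a lifted $n$-dimensional fold has the form $\alpha\circ\mathcal{P}\circ\beta$, where $\alpha,\beta$ are sense-preserving quasiconformal germs and $\beta(b)=0$.
\end{lemma}

\begin{proof}
Folding the longest side of $D=\prod_{i=1}^{n-1}[0,\mu^i]$, scaling by $\mu$ and permuting the coordinates maps $D$ onto itself. Let $h:\widehat D\to\widehat D$ be the lift, let $\iota:\widehat D\to S^{n-1}$ be bi-Lipschitz, and set $\mathcal{P}(r\iota(z))=r^{\mu}\iota(h(z))$. In the coordinates $(z,\log r)$, the derivative of every iterate is almost everywhere a similarity. Hence $\mathcal{P}$ is uqr. It is the cone over a lifted fold followed by a radial stretch, so it is quasiconformally equivalent to $W$ on $\R^n$. The same is true locally of a lifted fold at a branch point. The equivalences may be taken sense-preserving because $W$ commutes with a reflection.
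\end{proof}

\section{The model map}

Fix an integer $p\geq2$. Let $R=[0,p]\times[0,2]$ and $P=R\times[0,1]$, with coordinates $(x,y,s)$, and write $\pi=\pi_P$ and $\Gamma=\Gamma_P$. We call $\{y=0\}$ the {\it floor}. In the winding map of $\R^3$ we take $\zeta=s+iy$, so its axis is the $x$-axis. Let
\[ \Sigma=P\cap\Big(\{y=1\}\cup\bigcup_{j=1}^{p-1}\{x=j,\ y\leq1\}\Big).\]
Let $I_1,\ldots,I_p$ be the components of $[0,p]\setminus\bigcup_{j=1}^{p-1}[j-\frac14,j+\frac14]$, in order. The {\it lakes} are
\[ A_0=P\cap\{y>\tfrac54\},\qquad A_j=I_j\times[0,\tfrac34)\times[0,1]\quad(1\leq j\leq p).\]
Their complement $M$ in $P$ is compact, and contains all points of $P$ within $\frac14$ of $\Sigma$.

We will construct a map $g:P\to P$ depending on a large power of four, denoted by $m$. \emph{In this section and the next, constants may depend on $p$ but never on $m$.}

\subsection{Construction}

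The first two steps do not involve $m$.

\medskip
\noindent{\it Step 1: moving from one lake to the next.} Let $o=(\frac12,0)\in R$. We choose diffeomorphisms $\theta_1,\ldots,\theta_p$ of $R$ and $\Theta_1,\ldots,\Theta_{p-1}$ of $P$ that are regular everywhere, preserve the floor, and are the identity for $y\geq\frac12$ and for $x$ near $0$ or $p$. We require that $\theta_j(o)=(j-\frac12,0)$, and that $\Theta_j$ equals $\theta_j\times\id$ near $s=0$ and $\theta_{j+1}\times\id$ near $s=1$. We also require that $\Theta_j(o,s)\in\Sigma$ only for $s=\frac23$, and that for small $(x,y,s)$
\begin{equation}
\label{eq:rot}
\Theta_j(\tfrac12+x,\,y,\,\tfrac23+s)=(j+s,\,y,\,\tfrac23-x).
\end{equation}

To obtain these maps, let $\phi_t$ be the flow of a vector field with compact support in $(0,p)$ that equals $1$ near $[\frac12,p-\frac12]$. Let $\chi(y)$ be a smooth cut-off, equal to $1$ near $0$ and to $0$ for $y\geq\frac12$. Put $\theta_j(x,y)=(\phi_{(j-1)\chi(y)}(x),y)$. Let $c(s)$ increase smoothly from $j-1$ to $j$, be constant near $0$ and $1$, and pass through $j-\frac12$ at $s=\frac23$ with positive derivative. The shear $(\phi_{c(s)\chi(y)}(x),y,s)$ has every property required of $\Theta_j$ except \eqref{eq:rot}.

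On the floor, the derivative of the shear at $(\frac12,\frac23)$ and the rotation in \eqref{eq:rot} both have positive determinant and positive entry $\partial x/\partial s$. Such matrices form a connected set. Join the two germs by a path of germs with these properties, and traverse it slowly as a function of the logarithm of the distance from $(\frac12,\frac23)$. This corrects the germ by an isotopy of the floor with small support, and creates no new crossing of $x=j$. We extend the correction to $P$ by keeping it constant for small $y$ and then undoing the isotopy as $y$ increases.

\medskip
\noindent{\it Step 2: the cross-section.} Let $I=[\frac12-\omega,\frac12+\omega]\times\{0\}$, where $\omega$ is a negative power of two. Take $\omega$ so small that $\theta_j(I)\times[0,1]\subset A_j$, that \eqref{eq:rot} describes $\Theta_j$ near $I\times\{\frac23\}$, and that $\Theta_j(I\times\{s\})$ meets $\Sigma$ only for $s=\frac23$.

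Choose a bi-Lipschitz homeomorphism $T:[0,1]^2\to R$ taking the bottom side onto $I$ and the top side onto the top side. In complex notation, we require that
\begin{equation}
\label{eq:T}
T(\zeta)=\begin{cases}
\frac12-\omega+\zeta^2/|\zeta| & \text{near } 0,\\
\zeta-\frac16 & \text{near } \frac23,\\
\frac12+\omega-(\zeta-1)^2/|\zeta-1| & \text{near } 1,
\end{cases}
\end{equation}
and that $T$ is regular except at $0$, $1$ and the pre-images of the two lower corners of $R$. For example, halve angles at these two pre-images and use translations at the upper corners. Along the rest of the boundary, define $T$ so that it extends smoothly by reflection, and then fill in by the smooth Schoenflies Theorem.

\medskip
\noindent{\it Step 3: a long thin box.} Let $\ell$ be the power of two in $[2pm,4pm)$, and let $t_j=2jm$ for $1\leq j\leq p-1$. Removing the intervals $(t_j,t_j+1)$ from $[0,\ell]$ leaves closed intervals $L_1,\ldots,L_p$. Define a diffeomorphism $\Theta$ of $R\times[0,\ell]$ to be $\theta_j\times\id$ on $R\times L_j$, and the translated copy of $\Theta_j$ on $R\times[t_j,t_j+1]$. On the box $Q_0=[0,\ell]\times[0,1]\times[0,m]$, set
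\[ \Phi(t,y,s)=\pi\big(\Theta(T(\tau(s)+iy),\,t)\big)\in P.\]
The Lipschitz constant of $\Phi$ is bounded independently of $m$. Hence there is $\eta>0$ such that the rectangles
\[ R_0=[0,\ell]\times[1-\eta,1],\qquad R_j=L_j\times[0,\eta]\quad(1\leq j\leq p)\]
satisfy $\Phi(R_j\times[0,m])\subset A_j$ for $0\leq j\leq p$. Let $N$ be the closure of their complement in $[0,\ell]\times[0,1]$.

\medskip
\noindent{\it Step 4: laying the box along $\Sigma$.} Consider the following path in $mR$ from $(0,m)$ to $(mp,m)$. It follows the line $y=m$, except that for each $1\leq j\leq p-1$ it descends along $x=mj-10$, runs along the floor, and returns along $x=mj+10$. Round off all corners in the same way, within distance $5$ of the corner and with curvature at most $\frac12$.

Parametrize the result by $\gamma:[0,\ell]\to mR$, with $\gamma(t_j+\frac23)=(mj,0)$ and with unit speed where $y\leq10$ and on the first and last unit intervals. The lengths of the pieces and of their parameter intervals are all comparable to $m$. We can therefore keep $|\gamma'|$ bounded below, and the first three derivatives of $\gamma$ bounded, independently of $m$. With $\nu$ the left unit normal, put
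\[ e(t,y)=\gamma(t)+y\nu(t),\qquad (t,y)\in N.\]
This is an embedding. Its image meets the floor only for $t\in[t_j,t_j+1]$, where $e$ is a translation. It leaves one region of $mR$ above it and $p$ regions below it, all piecewise smooth Jordan domains without cusps. By the bi-Lipschitz Schoenflies Theorem \cite{Tukia}, we may extend $e$ to a bi-Lipschitz homeomorphism $[0,\ell]\times[0,1]\to mR$ that maps $R_0,\ldots,R_p$ onto the closures of these regions. No uniformity in $m$ is needed for this extension. The model map is
\[ g(x,y,s)=\Phi\big(e^{-1}(mx,my),\,ms\big).\]

\begin{lemma}
\label{lem:model}
The map $g$ is a composition of bi-Lipschitz homeomorphisms between boxes and $\log_2(\ell m)$ folds. For large $m$, we have $g(\overline{A_j})\subset A_j$ for every $j$, and $g^{-1}(M)$ lies within $20/m$ of $\Sigma$.
\end{lemma}

\begin{proof}
The first claim is read off from the definition. For large $m$, the set $m\overline{A_j}$ lies in $e(R_j)\times[0,m]$. Finally, $mg^{-1}(M)\subset e(N)\times[0,m]$, which lies within $20$ of $m\Sigma$.
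\end{proof}

\subsection{Charts for the iterates}

Let
\[ V=\big\{(j,0,\sigma):1\leq j\leq p-1,\ \sigma\in\{\tfrac23-\omega,\tfrac23,\tfrac23+\omega\}\big\}\subset\Sigma.\]
The {\it standard maps} at $w\in\Sigma$ are $\xi\mapsto\pi(w+\xi)$ and, if $w\in V$, also $\xi\mapsto\pi(w+W(\xi))$. We say they are of the first and second kind. For small $\xi$, either map sends $\xi$ to a point at distance $|\xi|$ from $w$.

Given $Y:\R^3\to P$, a {\it chart for $Y$ at $w$} of radius $r$ is a smooth embedding $\kappa:\overline{B(0,r)}\to\R^3$ such that $Y\circ\kappa$ is a standard map at $w$. By its image we mean $\kappa(B(0,r))$. A smooth map $\kappa$ is {\it $C$-controlled} if $|D\kappa|$, $|(D\kappa)^{-1}|$ and $|D^2\kappa|$ are at most $C$.

We first find charts for the following maps of $\R^3$:
\[ Y_0(z)=g(\pi(z/m)),\qquad Y_v(z)=Y_0(mv+W(z))\quad(v\in V).\]

\begin{lemma}
\label{lem:onestep}
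For each $w\in\Sigma$ there are $r(w),C>0$ with the following property. If $m$ is large, $r\leq r(w)$ and $Y$ is $Y_0$ or some $Y_v$, then $Y^{-1}(B(w,r))$ is covered by the images of $C$-controlled charts for $Y$ at $w$ of radius $r$.
\end{lemma}

\begin{proof}
Charts can be restricted, so it is enough to find one small radius. We will use the fact that if an isometry $\iota$ preserves the $x$-axis, then $\iota\circ W=W\circ\iota'$ for another such isometry $\iota'$.

Consider first $\Phi\circ\pi_{Q_0}$. The lines corresponding to the lower corners of $R$ are mapped into $A_1$ and $A_p$. By the choice of $\omega$, the only points of $\Phi^{-1}(\Sigma)$ where $\Phi$ is not regular are therefore $(t_j+\frac23,0,i)$ with $i\in\Z$. By \eqref{eq:rot} and \eqref{eq:T}, each of these is the centre of an isometric chart of the second kind at $(j,0,\frac23\pm\omega)$. Thus every point in the fibre over $w$ is the centre of a chart. Up to translation, the restrictions of $\Phi\circ\pi_{Q_0}$ to cubes of side three with integer vertices come from a finite list independent of $m$. Compactness now gives the conclusion for $\Phi\circ\pi_{Q_0}$.

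Points that $\Phi$ maps within $\frac18$ of $\Sigma$ lie a definite distance from the sets $R_j\times[0,m]$. On a ball of definite radius about such a point, $e\times\id$ is regular, and the associated local diffeomorphism is uniformly controlled. Composing charts with this diffeomorphism, and then with elements of $\Gamma_{mP}$, proves the lemma for $Y_0$.

Now let $v\in V$ have last coordinate $\sigma$, and let $X$ be the line $\{y=0,\ s=m\sigma\}$. Since $m$ is a large power of four, $m\sigma\equiv\frac23\pmod2$. Where $X$ meets $e(N)\times[0,m]$, the map $Y_0$ therefore traces the curves $\Theta_j(o,\cdot)$. Up to $\Gamma_{mP}$, the only points of $X\cap Y_0^{-1}(\Sigma)$ are thus $z_j=(mj,0,m\sigma)$. On a neighbourhood of definite size, \eqref{eq:rot} and \eqref{eq:T} give
\[ Y_0(z_j+(x,y,s))=\pi(j+x,\,y,\,\tfrac23-s).\]
So if a chart $\kappa$ for $Y_0$ at $w$ is centred on $X$, then $w=(j,0,\frac23)\in V$ for some $j$, and we may take $\kappa$ to be an isometric chart of the first kind mapping the $x$-axis to $X$. Write $\kappa\circ W=mv+W\circ\kappa'$ with $\kappa'$ an isometry. Then $\kappa'$ is a chart of the second kind for $Y_v$, and its image is the whole pre-image under $mv+W$ of the image of $\kappa$.

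The other points of $Y_0^{-1}(w)$ are at least some $c>0$ from $X$. This is because the fibres are discrete and, up to translations and reflections, the part of the construction within distance $1$ of $X$ that lies over $N$ does not depend on $m$. For small $r$, the charts centred at these points stay $c/2$ away from $X$. Their images are simply connected, and we compose them with the two branches of the inverse of $mv+W$. These branches are uniformly controlled at that distance from $X$.
\end{proof}

For $w\in\Sigma$, take those of the planes $y=1$ and $x=1,\ldots,x=p-1$ that contain $w$, and let $Z_w$ be their union translated by $-w$. It consists of one or two coordinate planes. Choose $0<r_w<\min\{r(w),\frac18\}$ so that:
\begin{enumerate}[(i)]
\item any of the planes just listed, and any mirror of $\Gamma$, that meets $B(w,2r_w)$ contains $w$;
\item the closed balls $\overline{B(w,r_w)}$ with $w\in V$ are disjoint;
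\item for $w\notin V$, the ball $\overline{B(w,r_w)}$ misses the three lines through $V$ parallel to the $x$-axis.
\end{enumerate}
Fix a finite set $\mathcal{W}\subset\Sigma$ such that the balls $B(w,r_w/4)$, $w\in\mathcal{W}$, cover $\Sigma$. None of these choices depends on $m$.

For $k\geq0$, a {\it $k$-chart} is a chart for $g^k\circ\pi$ at some $w\in\mathcal{W}$ of radius $r_w$. If $\kappa$ is a $k$-chart, then so is its composition with any element of $\Gamma$.

\begin{lemma}
\label{lem:charts}
There is $C_0\geq1$ such that the following hold for all large $m$ and all $k\geq0$.
\begin{enumerate}[(i)]
\item Two $k$-charts $\kappa,\kappa'$ at the same point $w$ either have disjoint images or satisfy $\kappa'=\kappa\circ\sigma$. Here $\sigma$ changes the signs of some coordinates, none of them normal to a plane of $Z_w$.
\item All transition maps between $k$-charts are $C_0$-controlled.
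\item The images of the $k$-charts at $w$ cover $(g^k\circ\pi)^{-1}(B(w,r_w))$.
\item Every $(k+1)$-chart has the form $\kappa\circ(\psi/m)$, where $\kappa$ is a $k$-chart at some $w$, the map $\psi$ is $C_0$-controlled, and the image of $\psi/m$ lies within $C_0/m$ of $Z_w\cap B(0,r_w/3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|g^k(\pi(\kappa(\xi)))-w|=|\xi|$, the image of a $k$-chart at $w$ is a component of the set in (iii). Two such images are therefore equal or disjoint. Suppose they are equal, and let $\sigma=\kappa^{-1}\circ\kappa'$. The fibres of a standard map in $B(0,r_w)$ are the orbits of a group of sign changes. For the first kind, this group comes from the mirrors through $w$. For the second kind, it is generated by the sign changes of $y$ and $s$. Comparing generic fibres shows that $\kappa$ and $\kappa'$ are of the same kind, so $\sigma$ preserves each orbit. On a dense open set, $\sigma$ then agrees locally with an element of the group. As $D\sigma$ is continuous, a single element serves throughout. This proves (i).

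Next take charts at different points. By the choice of radii, their overlap is a definite distance from the axis of any chart of the second kind. The same argument shows that the transition map is locally a composition of isometries and, possibly, of $W$ or a branch of $W^{-1}$ at a definite distance from the axis. This proves (ii).

We prove (iii) and (iv) together by induction. For $k=0$, (iii) holds with isometric charts. Assume (iii) for $k$, and suppose that $g^{k+1}(\pi(z))\in M$. By Lemma \ref{lem:model}, the point $g^k(\pi(z))$ is within $20/m$ of $\Sigma$. Standard maps preserve the distance from the centre and from the planes of $Z_w$. So for large $m$ there is a $k$-chart $\kappa$ at some $w$ with
\begin{equation}
\label{eq:inchart}
z=\kappa(\xi),\qquad |\xi|<r_w/3,\qquad \dist(\xi,Z_w)\leq20/m.
\end{equation}
The map $g^{k+1}\circ\pi\circ\kappa(\cdot/m)$ is a restriction of $Y_0(mw+\cdot)$ or of $Y_w$. If $g^{k+1}(\pi(z))\in B(w',r_{w'})$ with $w'\in\mathcal{W}$, then Lemma \ref{lem:onestep} provides a uniformly controlled chart $\psi$ for the latter map at $w'$, with $m\xi$ in its image. The image of $\psi/m$ has diameter $O(1/m)$. For large $m$, the map $\kappa\circ(\psi/m)$ is therefore defined, and is a $(k+1)$-chart whose image contains $z$. This gives (iii) for $k+1$. By (i), every $(k+1)$-chart arises in this way up to a sign change, which gives (iv).
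\end{proof}

\section{Corrugations}

The main aim of this section is to find changes of variable under which the $k$-charts, suitably rescaled, are controlled uniformly in $k$. We start with a local lemma. It makes the Jacobian of a map large along a plane, at a fixed cost in the Lipschitz constant. What matters is that only $c'$ depends on $b$ and $c$.

\begin{lemma}
\label{lem:corr}
Let $r,b,c>0$ and $a\geq1$. There are a constant $c'$ and a rule that assigns to each smooth $u:B(0,r)\to\R^3$ with
\[ \max_i|\partial_iu|\leq a,\qquad |\det Du|\geq b,\qquad |D^2u|\leq c\]
a smooth map $u^*:B(0,r)\to\R^3$ such that:
\begin{enumerate}[(i)]
\item $u^*=u$ outside $B(0,3r/4)$, and $|u^*-u|\leq1$;
\item $\max_i|\partial_iu^*|\leq125a$, $|\det Du^*|\geq|\det Du|/64$ and $|D^2u^*|\leq c'$;
\item $|\det Du^*|\geq\frac12$ on $\{\xi_3=0\}\cap B(0,r/2)$;
\item $(\iota\circ u\circ\sigma)^*=\iota\circ u^*\circ\sigma$ whenever $\iota$ is an isometry of $\R^3$ and $\sigma(\xi)=(\pm\xi_1,\pm\xi_2,\xi_3)$.
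\end{enumerate}
\end{lemma}

\begin{proof}
We modify $u$ three times, for $i=1,2,3$ in turn. In each step, $u$ and $a,b,c$ denote the current map and its bounds. Write $u_j=\partial_ju$, and let $E_i$ be the span of the $u_j$ with $j<i$.

Let $X$ be the unit vector orthogonal to both $u_j$ with $j\neq i$ for which $X\cdot u_i>0$. Then $X\cdot u_i\geq b/a^2$. For $i=1,2$, let $Y$ be the unit vector along the component of $u_3$ orthogonal to $E_i$. For $i=3$, let $Y=0$. Both $X$ and $Y$ are orthogonal to $E_i$, and $X\cdot Y=0$. The Lipschitz constants of these fields are bounded in terms of $a,b,c$.

Choose a smooth even function $A$ of period one and mean zero, equal to $1$ near $\frac12\Z$, with $|A|\leq1$ and $A\geq-b/(2a^2)$. Choose a smooth odd function $B$ of period one with $|B|\leq a+1$, and with equality wherever $A\neq1$. Let $\chi$ be a radial cut-off with values in $[0,1]$, equal to $1$ on $B(0,r/2)$ and supported in $B(0,3r/4)$. We aim to replace the column $u_i$ by
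\[ v=u_i+\chi\cdot\big(A(\xi_i/\epsilon)X+B(\xi_i/\epsilon)Y\big).\]
We have $|v|\leq4a$. The replacement multiplies the determinant by $(v\cdot X)/(u_i\cdot X)\geq\frac12$. Where $\chi=1$, we have $v\cdot X\geq1$ if $A=1$. If instead $A\neq1$ and $i\leq2$, then $|v\cdot Y|\geq1$. Hence
\begin{equation}
\label{eq:dist}
\dist(v,E_i)\geq1
\end{equation}
on $B(0,r/2)$ for $i=1,2$, and on $\{\xi_3=0\}\cap B(0,r/2)$ for $i=3$.

Let $\widehat A,\widehat B$ be the primitives of $A,B$ that vanish at $0$. They are periodic, with $\widehat A$ odd and $\widehat B$ even. Let $\widetilde X,\widetilde Y$ be the convolutions of $X,Y$ with a radial mollifier of radius $\delta<r/8$. The new map is
\[ u+\epsilon\chi\cdot\big(\widehat A(\xi_i/\epsilon)\widetilde X+\widehat B(\xi_i/\epsilon)\widetilde Y\big).\]
Given a tolerance $\rho>0$, choose first $\delta$ and then $\epsilon$, depending only on $r,a,b,c,\rho$. We can arrange that the new map is within $\frac13$ of $u$, that its $i$th column is within $\rho$ of $v$, and that its other columns are within $\rho$ of the old ones. Because of the mollification, its second derivatives are bounded in terms of the same data. For small $\rho$, its columns have length at most $5a$, and its Jacobian is at least a quarter of the old one in absolute value. Three steps give (i) and (ii).

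Now $|\det Du|=\prod_i\dist(u_i,E_i)$, and each column is changed only by small errors after its own step. If the tolerances are small enough, \eqref{eq:dist} shows that each of the three factors for $u^*$ is at least $\frac9{10}$ on $\{\xi_3=0\}\cap B(0,r/2)$. This gives (iii).

Each step commutes with isometries of the target. Changing the sign of $\xi_j$, with $j\leq2$ and $j\neq i$, changes the sign of neither $X$ nor $Y$. Changing the sign of $\xi_i$, with $i\leq2$, reverses $X$ but not $Y$, and this matches the parities of $\widehat A$ and $\widehat B$. This gives (iv).
\end{proof}

\begin{proposition}
\label{prop:H}
There are constants $L,C$ and a power of two $\Lambda$ with the following property. For all large $m$, and $\lambda=m/\Lambda$, there are smooth diffeomorphisms $H_0=\id,H_1,H_2,\ldots$ of $\R^3$ that commute with $\Gamma$ and satisfy:
\begin{enumerate}[(i)]
\item $\lambda^kH_k\circ\kappa$ is $L$-controlled for every $k$-chart $\kappa$;
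\item $H_{k+1}=H_k$ outside $(g^k\circ\pi)^{-1}(M)$;
\item $H_{k+1}\circ H_k^{-1}$ is $C$-bi-Lipschitz and moves points by at most $C\lambda^{-k}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We will specify $L\geq1$ below, and then take $\Lambda\geq L$. The $0$-charts are isometries, so (i) holds for $k=0$. Suppose that $H_k$ satisfies (i). Starting from $H=H_k$, we modify $H$ finitely many times, keeping track of the maps
\[ u_{\kappa}=\Lambda^{-1}\lambda^kH\circ\kappa\]
for all $k$-charts $\kappa$. Initially they satisfy the hypotheses of Lemma \ref{lem:corr} with $a=c=1$ and $b=(L\Lambda)^{-3}$.

There is one round for each $w\in\mathcal{W}$ and each plane of $Z_w$. In that round, number the coordinates so that the plane is $\xi_3=0$, and replace $u_{\kappa}$ by $u_{\kappa}^*$ for all $k$-charts $\kappa$ at $w$. By Lemma \ref{lem:charts}(i) and Lemma \ref{lem:corr}(iv), this gives a well-defined map $H$ that still commutes with $\Gamma$. It is smooth, because the change is supported in the closed set $(g^k\circ\pi)^{-1}(\overline{B(w,3r_w/4)})$, which the images of these charts cover.

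Lemma \ref{lem:charts}(ii) transfers the new bounds to all other $k$-charts. In one round, $a$ is multiplied by a factor depending only on $C_0$. At each point, the absolute value of the Jacobian drops by a factor of at most $64$. The second derivatives remain bounded in terms of the previous bounds.

Let $H_{k+1}$ be the map obtained after all the rounds, of which there are at most $2|\mathcal{W}|$. For every $k$-chart $\kappa$ at any $w$, we now have
\begin{equation}
\label{eq:C1}
|Du_{\kappa}|\leq C_1 \text{ everywhere},\qquad |\det Du_{\kappa}|\geq1/C_1\text{ on }Z_w\cap B(0,r_w/2),
\end{equation}
where \emph{$C_1\geq1$ depends only on $C_0$ and $|\mathcal{W}|$}. We also have, everywhere,
\begin{equation}
\label{eq:C2}
|\det Du_{\kappa}|\geq1/C_2,\qquad |D^2u_{\kappa}|\leq C_2,
\end{equation}
where $C_2$ may depend on $L$ and $\Lambda$, but not on $k$ or $m$.

In particular, $H_{k+1}$ is a local diffeomorphism. It commutes with the cocompact group $\Gamma$, so it is a bounded distance from the identity. It is therefore proper, and hence a diffeomorphism of $\R^3$. Property (ii) holds by construction. Property (iii) follows from (i) for $H_k$, from \eqref{eq:C1} and \eqref{eq:C2}, and from Lemma \ref{lem:corr}(i).

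It remains to check (i) for $k+1$. Write a $(k+1)$-chart as $\kappa\circ(\psi/m)$, as in Lemma \ref{lem:charts}(iv). Since $\lambda\Lambda=m$, the map to be controlled is
\[ U=\lambda^{k+1}H_{k+1}\circ\kappa\circ(\psi/m)=m\,u_{\kappa}\circ(\psi/m).\]
If $m$ is large in terms of $C_0,C_1,C_2$, then \eqref{eq:C1} and \eqref{eq:C2} give $|\det Du_{\kappa}|\geq1/(2C_1)$ on the image of $\psi/m$. Consequently
\[ |DU|\leq C_0C_1,\qquad |(DU)^{-1}|\leq2C_0C_1^3,\qquad |D^2U|\leq C_0C_1+C_0^2C_2/m.\]
We therefore set $L=2C_0C_1^3$, then choose $\Lambda\geq L$, which determines $C_2$, and finally take $m$ large. None of these choices depends on $k$, and the induction is complete.
\end{proof}

Each $H_k$ preserves every mirror of $\Gamma$. Being a bounded distance from the identity, it also preserves the orientation and both sides of each mirror. Hence $H_k(P)=P$.

\section{Uqr maps with many exceptional points}

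Fix $n\geq3$, and take $m$ so large that the results above apply and $\lambda\geq2$. From now on constants may depend on $m$. Let $Q=P\times[0,1]^{n-3}$ and $S=\widehat Q$. Since $\lambda$ is a power of two, the map
\[ (z,t_1,\ldots,t_{n-3})\mapsto(g(z),\tau(\lambda t_1),\ldots,\tau(\lambda t_{n-3}))\]
of $Q$ is a composition of folds and bi-Lipschitz homeomorphisms, where we fold the extra variables first. It lifts to a quasiregular map $G_0:S\to S$ of degree
\begin{equation}
\label{eq:deg}
d=2^N=\ell m\lambda^{n-3}\leq4pm^2\lambda^{n-3},
\end{equation}
where $N$ now denotes the number of folds. We keep the names $A_j$ and $M$ for the subsets of $S$ lying over $A_j\times[0,1]^{n-3}$ and $M\times[0,1]^{n-3}$, and the name $H_k$ for the lift of $H_k\times\id$.

\subsection{Inside the lakes}

We first gather all of the degree at one point of each lake.

\begin{lemma}
\label{lem:lakes}
There are a quasiregular map $G:S\to S$ of degree $d$, points $a_j$ and domains $D_j$ with $a_j\in D_j\subset A_j$, such that for $0\leq j\leq p$:
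\begin{enumerate}[(i)]
\item $G=G_0$ on $G_0^{-1}(M)$, and $G^{-1}(A_j)=G_0^{-1}(A_j)$;
\item $G(A_j)\subset D_j$;
\item $G|_{D_j}$ is quasiconformally conjugate to $\mathcal{P}^N$ on a ball $B(0,r)$ with $r<1$, and $a_j$ corresponds to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $G_0=w_N\circ\cdots\circ w_1$, where $w_i:S_{i-1}\to S_i$ is a lifted fold composed with bi-Lipschitz homeomorphisms, and $S_0=S_N=S$. Fix $j$, and set $\Omega_N=A_j$ and $\Omega_{i-1}=w_i^{-1}(\Omega_i)$.

We claim that $\Omega_{i-1}$ contains a branch point $b_i$ of $w_i$. It is enough to find in it a segment on the boundary of the box being folded that runs the full length of the folded side, since we may then take the midpoint. For the folds of the extra variables, and for those taking $R\times[0,\ell]$ to $P$, the set is a product in the folded direction and meets the face $y=0$ or $y=2$. For the folds that make up $\tau(s)$ in the definition of $\Phi$, we use a segment in the $s$-direction with $t\in L_j$ and $y=0$ if $j\geq1$, and with $y=1$ if $j=0$. This proves the claim. As $\{b_i\}$ is a whole fibre of $w_i$, downward induction shows that every $\Omega_i$ is connected.

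The closure of $A_j$ is a box doubled along a union of its facets. This union contains exactly one of the two facets normal to the $y$-axis, and so it is a disk. Hence $\overline{A_j}$ is a piecewise linear ball, and there is a sense-preserving bi-Lipschitz map $\varphi$ of $A_j$ onto $B(0,1)$. Let $a_j=\varphi^{-1}(0)$. By Lemma \ref{lem:model}, $\overline{A_j}\subset\Omega_0$.

By Lemma \ref{lem:power}, we have $w_i=\alpha_i\circ\mathcal{P}\circ\beta_i$ near $b_i$. Theorem \ref{thm:annulus} provides quasiconformal maps $h_i$ of $S_i$, with compact support in $\Omega_i$, such that
\begin{align*}
h_0&=\beta_1^{-1}\circ\varphi &&\text{near } a_j,\\
h_i&=\beta_{i+1}^{-1}\circ\alpha_i^{-1} &&\text{near } w_i(b_i),\quad 0<i<N,\\
h_N&=\varphi^{-1}\circ\alpha_N^{-1} &&\text{near } w_N(b_N).
\end{align*}
The map $h_N\circ w_N\circ\cdots\circ h_1\circ w_1\circ h_0$ agrees with $G_0$ outside $\Omega_0$ and maps $\Omega_0$ onto $A_j$. It equals $\varphi^{-1}\circ\mathcal{P}^N\circ\varphi$ on $D_j=\varphi^{-1}(B(0,r))$ for some small $r$, and we may assume that $\mathcal{P}^N(B(0,r))\subset B(0,r/2)$.

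The image of $\overline{A_j}$ under this map is compact in $A_j$. In the coordinate $\varphi$, post-compose with a radial bi-Lipschitz map that pushes this compact set into $B(0,r)$, and is the identity on $B(0,r/2)$ and near the unit sphere. This gives (i)--(iii) for this $j$. The sets $\Omega_i$ belonging to different lakes are disjoint, so we can treat all the lakes at once.
\end{proof}

\subsection{Passing to the limit}

Set
\[ M_k=G^{-k}(M),\qquad X_k=H_k(M_k),\qquad f_k=H_k\circ G\circ H_{k+1}^{-1}.\]
Then $M_k=G_0^{-k}(M)$, and $G^k=G_0^k$ on this set. By Lemma \ref{lem:model}, $M_{k+1}$ lies in the interior of $M_k$. For $i\geq k$ we have $H_i=H_k$ outside $M_k$, and so $H_i(M_k)=X_k$. In particular, $X_{k+1}$ lies in the interior of $X_k$, and every $H_i$ is the identity on the lakes.

For a linear map $A$, we write $A\asymp t$ if $t|h|/C\leq|Ah|\leq Ct|h|$ for all $h$, where $C$ is independent of the point and of all indices. We have
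\begin{equation}
\label{eq:exp}
D(G^k\circ H_k^{-1})\asymp\lambda^k\quad\text{almost everywhere on }X_k.
\end{equation}
Indeed, for $k\geq1$ the $P$-coordinate of a point of $M_k$ lies in the image of a $(k-1)$-chart, by \eqref{eq:inchart}. Standard maps have derivative $\asymp1$, so Proposition \ref{prop:H}(i) gives $D(g^{k-1}\circ H_{k-1}^{-1})\asymp\lambda^{k-1}$ at the corresponding point. Moreover $Dg\asymp1$ and $D(H_{k-1}\circ H_k^{-1})\asymp1$, while the extra variables are stretched by exactly $\lambda^k$.

\begin{lemma}
\label{lem:limit}
The maps $f_k$ converge uniformly to a uqr map $f:S\to S$ of degree $d$. Moreover, $f=f_k$ outside $X_{k+1}$, and $f=G$ on the lakes.
\end{lemma}

\begin{proof}
For $z\in S$, let $\nu_k(z)$ be the largest $\nu\leq k$ with $z\in M_{\nu}$, or $0$ if $z\notin M$. If $\nu=\nu_k(z)<k$, then $H_k=H_{\nu+1}$ near $z$. By \eqref{eq:exp} and Proposition \ref{prop:H}(iii), for almost every $z$ we therefore have
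\begin{equation}
\label{eq:exp2}
D(G^{\nu}\circ H_k^{-1})\asymp\lambda^{\nu}\quad\text{at }H_k(z),\quad\text{where }\nu=\nu_k(z).
\end{equation}

For $i\geq1$, consider the quasiregular map
\[ \Psi=f_k\circ f_{k+1}\circ\cdots\circ f_{k+i-1}=H_k\circ G^i\circ H_{k+i}^{-1}\]
at the point $H_{k+i}(z)$, and let $\nu=\nu_{k+i}(z)$. If $\nu\geq i$, then $\nu_k(G^i(z))=\nu-i$. Since
\[ (G^{\nu-i}\circ H_k^{-1})\circ\Psi=G^{\nu}\circ H_{k+i}^{-1},\]
two applications of \eqref{eq:exp2} give $D\Psi\asymp\lambda^i$. If $\nu<i$, then $G^{\nu+1}(z)$ and all its forward images lie in one lake $A_j$. Locally we then have
\[ \Psi=G^{i-\nu}\circ(G^{\nu}\circ H_{k+i}^{-1}).\]
The map in brackets has bounded distortion by \eqref{eq:exp2}. All but at most two of the remaining applications of $G$ take place in $D_j$, where the iterates of $G$ have bounded dilatation. Hence $\Psi$ is $K$-quasiregular, with $K$ independent of $i$ and $k$.

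Next, we have
\[ f_{k+1}=(H_{k+1}\circ H_k^{-1})\circ f_k\circ(H_{k+1}\circ H_{k+2}^{-1}).\]
Since $f_k$ maps $S\setminus X_{k+1}$ into $S\setminus X_k$, this gives $f_{k+1}=f_k$ outside $X_{k+1}$. The case $i=1$ above shows that $Df_k\asymp\lambda$ almost everywhere on $X_1$. The $f_k$ are thus uniformly Lipschitz on balls of a fixed radius centred in $X_2$. By Proposition \ref{prop:H}(iii), the uniform distance from $f_{k+1}$ to $f_k$ is $O(\lambda^{-k})$.

Hence the $f_k$ converge uniformly to a map $f$ of degree $d$. For fixed $i$, the maps $\Psi$ converge uniformly to $f^i$ as $k\to\infty$, and so $f^i$ is $K$-quasiregular. Finally, every $f_k$ equals $G$ on the lakes.
\end{proof}

\subsection{The main theorem}

\begin{theorem}
\label{thm:main}
Let $n\geq3$, let $p\geq2$, and let $E=\{a_0,\ldots,a_p\}$ be any set of $p+1$ points in $S^n$. Then there is a uqr map $f:S^n\to S^n$ such that:
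\begin{enumerate}[(i)]
\item $\mathcal{E}(f)=E$, and $f^{-1}(a_j)=\{a_j\}$ for each $j$;
\item $F(f)$ has exactly $p+1$ components, namely the basins $U_j$ of the points $a_j$, and each is completely invariant;
\item $J(f)$ is a continuum, and $\partial U_j=J(f)$ for each $j$.
\end{enumerate}
Moreover, given $\epsilon>0$, we can choose $f$ so that $\dim_HJ(f)<n-1+\epsilon$.
\end{theorem}

\begin{proof}
We may assume that $\epsilon<1$. Let $f$ be the map of Lemma \ref{lem:limit}, with the points $a_j$ of Lemma \ref{lem:lakes}. It is enough to prove the assertions for this map, since some bi-Lipschitz homeomorphism $S\to S^n$ takes these points to the prescribed ones.

Near $a_j$, the map $f$ is conjugate to $\mathcal{P}^N$. So $a_j$ is a superattracting fixed point with local index $2^N=d$, and hence $f^{-1}(a_j)=\{a_j\}$. Its basin $U_j=\bigcup_kf^{-k}(A_j)$ is completely invariant, and $\partial U_j=J(f)$. Every component of $f^{-k}(A_j)$ contains a pre-image of $a_j$ under $f^k$, and therefore contains $a_j$. Thus $U_j$ is connected, and is a Fatou component.

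By Lemma \ref{lem:limit}, $f$ maps $S\setminus X_{k+1}$ into $S\setminus X_k$. So every point outside $X=\bigcap_kX_k$ eventually lands in a lake. We now estimate the size of $X$. The map $G^k\circ H_k^{-1}$ has degree $d^k$, so \eqref{eq:exp} and a change of variables show that $X_k$ has volume $O(d^k\lambda^{-nk})$.

Furthermore, $X_k$ contains the $c\lambda^{-k}$-neighbourhood of $X_{k+1}$, for some $c>0$. To see this, write the $P$-coordinate of a point of $M_{k+1}$ as $\kappa(\xi)$, as in \eqref{eq:inchart}. The image of $\kappa$ lies in $(g^k\circ\pi)^{-1}(M)$. The embedding $H_{k+1}\circ\kappa$ has derivative $\asymp\lambda^{-k}$, so its image contains a ball of radius $c\lambda^{-k}$ about the image of $\xi$. Since $H_{k+1}(M_k)=X_k$, the claim follows.

Consequently $X$ can be covered by $O(d^k)$ balls of radius $2c\lambda^{-k}$, and \eqref{eq:deg} gives
\[ \dim_HX\leq\frac{\log d}{\log\lambda}\leq n-3+\frac{\log(4pm^2)}{\log(m/\Lambda)}.\]
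As $\Lambda$ does not depend on $m$, this is less than $n-1+\epsilon$ for large $m$. The set $S\setminus\bigcup_jU_j$ lies in $X$, and so has empty interior. It therefore equals $\bigcup_j\partial U_j=J(f)$. This proves (ii) and the bound on the dimension.

Exceptional points are periodic points in $F(f)$, and the only such points are the $a_j$. This proves (i). Finally, $U_1$ is a component of the complement of the continuum $\overline{U_0}$. Since the sphere is unicoherent, such a component has connected boundary. This proves (iii).
\end{proof}

\begin{corollary}
For $n\geq3$, the number of exceptional points of a quasiregular semigroup on $S^n$ has no bound depending only on $n$, even for semigroups with one generator. There is also no number $q_0(n)$ such that every closed backward invariant set with at least $q_0(n)$ points contains the Julia set.
\end{corollary}

\begin{proof}
Take the semigroup $\left<f\right>$ and the set $E$ of Theorem \ref{thm:main}, with $p$ large.
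\end{proof}

We finish by recovering the sharpness of Rickman's Picard Theorem.

\begin{corollary}[Rickman \cite{Rickman85}, Drasin and Pankka \cite{DP}]
For $n\geq3$ and any finite set $E\subset S^n$, there is a quasiregular map $\R^n\to S^n$ whose set of omitted values is exactly $E$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} to a finite set $E'\supset E$ with at least three points. On a small ball centred in $J(f)$, the iterates of $f$ omit $E'$ and do not form a normal family. Theorem \ref{thm:normal}(ii) gives a non-constant quasiregular limit $\Psi:\R^n\to S^n$ of rescaled iterates. Any value of $\Psi$ is taken with positive local index, and so is also taken by the approximating maps. Hence $\Psi$ omits $E'$.

The full set $E''$ of values omitted by $\Psi$ is finite. Choose a sense-preserving diffeomorphism $h$ of $S^n=\R^n\cup\{\infty\}$ that takes $E$ into the axis of the winding map $W$, and $E''\setminus E$ into the half-space $\{\operatorname{Im}\zeta>0\}$. The only fibres of $W$ contained in $h(E'')$ are the points of $h(E)$. Therefore $h^{-1}\circ W\circ h\circ\Psi$ omits exactly $E$.
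\end{proof}

\end{document}
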